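\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\title{Coassociative K3 Fibrations and Maximal Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Baraglia showed that $G_2$-manifolds fibred by flat coassociative tori correspond to maximal $3$-submanifolds of $\R^{3,3}$. We prove a counterpart for K3 fibres. Over a compact $3$-manifold with boundary, every maximal positive section of a flat bundle with fibre $H^2(K3,\R)=\R^{3,19}$ that avoids $(-2)$-classes is the limit of the period maps of torsion-free $G_2$-structures with shrinking coassociative K3 fibres, and maximality is necessary. This realises Donaldson's adiabatic limit by actual metrics when there are no singular fibres. We also compute the first correction to the maximal submanifold equation and show that it need not vanish.
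\end{abstract}

\section{Introduction}
Gukov, Yau and Zaslow \cite{gyz} proposed that string dualities for $G_2$-manifolds are governed by coassociative fibrations, with tori or K3 surfaces as fibres. For flat tori the local geometry was determined by Baraglia \cite[Theorem 5.1]{bar}. An immersion $u$ of a $3$-manifold $B$ into $H^2(T^4,\R)=\R^{3,3}$ with positive definite induced metric defines a closed $G_2$-structure $dvol_B+du$ on $B\times T^4$. This is torsion-free exactly when $u$ has zero mean curvature, and locally it is the general semi-flat fibration. Such submanifolds are called minimal in \cite{bar} and maximal in later work.\\

Donaldson \cite{don1} proposed that the same equation in $H^2(K3,\R)=\R^{3,19}$ describes K3 fibrations in the limit where the fibres shrink. A positive immersion $h$ avoiding $(-2)$-classes determines a family $M\to B$ of hyperk\"ahler K3 surfaces and a $3$-form $\lambda+\eps\omega$, the analogue of Baraglia's form with fibres of volume $\eps^2$. In general this form is not torsion-free. Donaldson showed that when $h$ is maximal and $B$ is a ball it extends to a formal power series solution in $\eps$. The absence of an existence theorem was noted by Li in \cite{li2}, and the perturbation to a torsion-free structure is still described as a hope in \cite[Remark 3]{li3}. Collapsing metrics are known in the case of K3 fibred Calabi--Yau $3$-folds \cite{li1}, where complex geometry is available.\\

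Our main result, Theorem \ref{main}, is this existence theorem. Let $B$ be any compact oriented $3$-manifold, with arbitrary monodromy allowed. Then $\lambda+\eps\omega$ is asymptotic to a family of torsion-free $G_2$-structures on $M$ if and only if $h$ is maximal. In that case the solutions are smooth up to the boundary, every fibre is exactly coassociative, and the period map equals $h$ on $\partial B$ and $h+O(\eps)$ in $C^\infty(B)$. If the induced metric on $B$ has no local parallel vector field, the holonomy is the whole of $G_2$. No smallness or nondegeneracy assumption on $h$ is made.\\

In Theorem \ref{defect} we compute the mean curvature of the period map to first order in $\eps$. It is cubic in the second fundamental form of $h$ and can be non-zero. So the rate $O(\eps)$ is attained, and Baraglia's theorem does not hold word for word with K3 fibres.\\

As in Fine's work \cite{fine} on fibred complex surfaces, we combine approximate solutions of arbitrarily high order with a polynomial bound for the inverse of the linearisation. The difficulty lies in the second step. Donaldson \cite{don2} showed that prescribing the $3$-form on the boundary is an elliptic problem, but it can have a kernel, and the sign of the Hessian of Hitchin's volume functional is not known in general. Proposition \ref{coercive} shows that in our situation the Hessian is definite modulo diffeomorphisms, uniformly as the fibres collapse. On forms that are harmonic along the fibres this is the stability of maximal submanifolds. On the remaining forms we use Hitchin's argument \cite{hit}, extension by zero as in \cite[Proposition 1]{don3}, and Korn's inequality.\\

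We do not treat singular fibres. Donaldson's proposal for closed $G_2$-manifolds, in which $h$ branches along a link over which the fibres have nodes, is not settled here.

\section{Families of hyperk\"ahler K3 surfaces}\label{secfam}
We recall some $G_2$ geometry and then describe the data attached to a positive section.\\

For a positive $3$-form $\phi$ with metric $g$ write $\Theta(\phi)=*\phi$. We use the following facts, which can be found in \cite{bry}, \cite[Chapter 10]{joy} and \cite[Section 2]{don2}.
\begin{enumerate}
\item[(G1)] The derivative of $\Theta$ is $*J$, where $J=\frac43\pi_1+\pi_7-\pi_{27}$. For a vector field $Y$ we have $*J\cL_Y\phi=\cL_Y\Theta(\phi)$ and $|\cL_Yg|\le C|\cL_Y\phi|$.
\item[(G2)] If $d\phi=0$ then $\iota_Y\phi\wedge d\Theta(\phi)=0$ for all $Y$, that is $*d\Theta(\phi)\in\Omega^2_{14}$. Moreover $|\nabla\phi|\le C|d\Theta|$ and $|{\rm Ric}|\le C(|\nabla d\Theta|+|d\Theta|^2)$.
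\item[(G3)] If $\phi$ is torsion-free, the Hodge Laplacian commutes with $G_2$-equivariant maps between forms, and $d^*\pi_{14}d\alpha=\frac23d^*d\alpha$ for $1$-forms $\alpha$. If $\gamma\in\Omega^2_{14}$ and $d^*\gamma=0$ then $d\gamma\in\Omega^3_{27}$.
\end{enumerate}
Put $Q(\chi,\chi')=-\langle J\chi,\chi'\rangle_{L^2}$ and $Q(\chi)=Q(\chi,\chi)$. Up to a negative factor this is the Hessian of the volume functional. Suppose $\phi$ and $\chi$ are closed and $Y$ vanishes on the boundary. Then (G1) and Stokes' theorem give
\begin{equation}\label{invariance}
Q(\cL_Y\phi,\chi)=-\int\chi\wedge\iota_Yd\Theta(\phi).
\end{equation}

Let $B$ be a compact connected oriented $3$-manifold, possibly with boundary. Let $\Lambda$ be the K3 lattice, and let $\cH\to B$ be a flat bundle with fibre $\Lambda\otimes\R$, monodromy in $O(\Lambda)$ and flat connection $\nabla$. Let $h$ be a smooth section of a flat affine bundle modelled on $\cH$. Locally $h$ is a map to $\R^{3,19}$.

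\begin{defn}
We call $h$ {\em admissible} if $g_B=\frac12dh\cdot dh$ is positive definite and no class in $\Lambda$ of square $-2$ is orthogonal to $dh(T_bB)$ for any $b\in B$. We call $h$ {\em maximal} if its mean curvature ${\rm tr}_{g_B}\nabla dh$ vanishes.
\end{defn}

By the Torelli theorem, an oriented positive $3$-plane orthogonal to no $(-2)$-class is the self-dual cohomology of a marked hyperk\"ahler K3 surface of unit volume. This surface is unique up to a unique isometry and depends smoothly on the plane (\cite[Chapter 12]{bes}, see also \cite{bar2}). So an admissible $h$ determines a K3 bundle $\pi:M\to B$ with cohomology bundle $\cH$. Its fibres $X_b$ have metrics $g_f$ and volume forms $\mu$. We identify $\cH_b$ with the harmonic $2$-forms on $X_b$. Classes normal to $h$ are then the anti-self-dual ones.

Let $e_i$ be an oriented orthonormal frame on $B$, let $\lambda=e^{123}$, and let $\omega_i$ represent $dh(e_i)$. Our orientation convention is that pointwise
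\[
\omega_1=e^{45}+e^{67},\qquad\omega_2=e^{46}-e^{57},\qquad\omega_3=-e^{47}-e^{56}.
\]
Let $\theta_{ij}=\theta_{ji}$ be the anti-self-dual harmonic form representing the second fundamental form $\nabla dh(e_i,e_j)$. The next lemma is a form of \cite[Lemmas 5 and 6]{don1}.

\begin{lem}\label{connection}
There is a unique connection on $M\to B$ such that, if $L_i$ is the Lie derivative along the horizontal lift of $e_i$, the forms $L_i\omega_j$ are harmonic on each fibre. It satisfies $L_i\mu=0$.
\begin{proof}
The derivatives of the $\omega_j$ along any lift of $e_i$ are closed, with self-dual parts $\sum_kS_{jk}\omega_k$. Since $\omega_j\wedge\omega_k=2\delta_{jk}\mu$, the matrix $S$ is a scalar plus a skew matrix. Adding a vertical field $W$ to the lift changes these two parts by non-zero multiples of $d^*W^\flat$ and $d^+W^\flat$. As $b_1(X_b)=0$, exactly one $W$ makes $S$ constant on the fibre. A closed form is harmonic if and only if its self-dual part is, which gives the first claim. Then $L_i\mu$ is a constant multiple of $\mu$, and the constant is zero because the volume is fixed.
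\end{proof}
\end{lem}

We split forms on $M$ into types $(p,q)$, with $p$ the horizontal degree. Then $d=d_f+d_H+F$, with terms of bidegrees $(0,1)$, $(1,0)$ and $(2,-1)$. Here $F$ is contraction with the curvature. Put
\[
\omega=\sum e^i\wedge\omega_i,\qquad\phi_0=\lambda+\omega,\qquad\Theta_0=\Theta(\phi_0)=\mu+\sum*_Be^i\wedge\omega_i.
\]
By Lemma \ref{connection} the forms $d_H\phi_0$ and $d_H\Theta_0$ are harmonic along the fibres, so they can be computed in cohomology. This gives
\begin{equation}\label{leading}
d_f\phi_0=d_H\phi_0=d_f\Theta_0=0,\qquad d_H\Theta_0=\lambda\wedge\textstyle\sum_i\theta_{ii}.
\end{equation}
A closed $3$-form $\Phi$ vanishing on the fibres has {\em period map} $\eps h'$ if the fibrewise cohomology class of $\Phi^{1,2}$ is $\eps\,dh'$. Locally this is the moduli space map of \cite[Section 2]{bar}.

Let $\Pi$ be the projection onto fibrewise harmonic forms, $G$ the fibrewise Green operator, and $K=d_f^*G$. Thus $d_fK+Kd_f=1-\Pi$. The operators $\Pi$ and $G$ commute with the Hodge star, the type projections and $J$ for $\phi_0$, because these are parallel along the fibres. For a section $u$ of $\cH$ put $\hat u=u-Kd_Hu$. The term $Kd_Hu$ is tensorial in $u$, and since $d_fd_Hu=0$ we have
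\begin{equation}\label{uhat}
d\hat u=\nabla u+Fu-(d_H+F)Kd_Hu,
\end{equation}
where $\nabla u=\Pi d_Hu$ is regarded as a $(1,2)$-form.

\begin{lem}\label{algebra}
For the structure $\phi_0$ we have $J\lambda=\frac13\phi_0-\lambda$. If $h$ is maximal and $u$ is a normal section of $\cH$ then $\nabla u\in\Omega^3_{27}$.
\begin{proof}
We have $\pi_1\lambda=\phi_0/7$ and $\pi_7\lambda=0$, which gives the first claim. The self-dual part of $\nabla u$ is $-\frac12\sum(u\cdot\theta_{ij})\,e^i\wedge\omega_j$, and its matrix of coefficients is symmetric and trace-free. Hence $\nabla u\wedge\phi_0=0$ and $\nabla u\wedge\Theta_0=0$, which characterises $\Omega^3_{27}$.
\end{proof}
\end{lem}

For cyclic permutations $(i,j,k)$ and $(n,l,m)$ of $(1,2,3)$ define functions on $M$ by
\begin{equation}\label{cofactor}
c_{in}=\langle\theta_{jl},\theta_{km}\rangle-\langle\theta_{jm},\theta_{kl}\rangle,
\end{equation}
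using the pointwise inner product. They determine the curvature of the connection.

\begin{lem}\label{curvature}
Let $W_i$ be the vertical part of the bracket of the lifts of $e_j$ and $e_k$, so that $F\mu=-\sum*_Be^i\wedge\iota_{W_i}\mu$. Then $\iota_{W_i}\mu=d_f\sigma_i$, where $\sigma_i=-\sum_nG(c_{in})\omega_n$.
\begin{proof}
Since $W_i$ preserves $\mu$ and $b_3(X_b)=0$, we can write $\iota_{W_i}\mu=d\sigma_i$ on the fibre, where $\sigma_i=\sum f_{in}\omega_n$ and the $f_{in}$ have mean zero. Then $W_i^\flat=d^*\sigma_i$. The identity $\iota_W\omega_l\wedge\omega_m=W^\flat\wedge\omega_n$ gives
\[
\cL_{W_i}\omega_l\wedge\omega_m=dd^*\sigma_i\wedge\omega_n=(\Delta f_{in})\mu.
\]
On the other hand $L_k\omega_l$ equals $\theta_{kl}$ plus a fibrewise constant combination of the $\omega$'s. Differentiating $\theta_{kl}\wedge\omega_m=0$ gives $L_j\theta_{kl}\wedge\omega_m=\langle\theta_{kl},\theta_{jm}\rangle\mu$. From $\cL_{W_i}=[L_j,L_k]-L_{[e_j,e_k]}$ we conclude that $\Delta f_{in}+c_{in}$ is constant on each fibre.
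\end{proof}
\end{lem}

It is convenient to keep the fibres of unit size. Put $\delta=\sqrt\eps$ and let $R_\delta$ multiply $(p,q)$-forms by $\delta^{-p}$. Then $\lambda+\eps\omega=\delta^3R_\delta\phi_0$, and $R_\delta\phi_0$ has metric $g_\delta=\delta^{-2}g_B+g_f$. The map $R_\delta$ commutes with $\Theta$, and
\[
d_\delta:=R_\delta^{-1}dR_\delta=d_f+\delta d_H+\delta^2F.
\]

\section{Formal coassociative fibrations}\label{secformal}
In this section and the next two, $h$ is admissible and maximal and $\partial B\ne\emptyset$. We first solve the equations to infinite order. Over a ball a result of this kind is \cite[Proposition 3]{don1}. We give a different argument that applies to any base.\\

Give $\cH$ the positive definite $L^2$ metric of the fibres, and for normal sections put $\cJ u=(\nabla^*\nabla u)^\perp$. By the second variation formula, $-\cJ$ is the linearisation of the mean curvature. The operator $\cJ$ is of Laplace type, and $\langle\cJ u,u\rangle=\|\nabla u\|^2$ if $u$ vanishes on $\partial B$. So its Dirichlet problem is uniquely solvable.

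By (\ref{leading}) and $d^2=0$, the $(3,1)$-form $F\omega$ is $d_f$-closed. Hence $F\omega=-d_f\lambda_1$ for a $(3,0)$-form $\lambda_1$ with $\Pi\lambda_1=0$, and $d_\delta(\phi_0+\delta^2\lambda_1)=0$.

\begin{prop}\label{formal}
There are formal power series $s$ and $\eta$ in $\delta$, with coefficients in $C^\infty(B)$ and $\Omega^2(M)$, such that
\begin{equation}\label{series}
\varphi=\phi_0+\delta^2\lambda_1+s\lambda+d_\delta\eta
\end{equation}
satisfies $\varphi=\phi_0+O(\delta^2)$ and $d_\delta\Theta(\varphi)=0$. Moreover $d_f\eta^{0,2}=0$ and $\delta\,\Pi\eta^{0,2}=\sum_{j\ge1}\delta^{2j}h_j$, where the $h_j$ are normal sections vanishing on $\partial B$.
\begin{proof}
Call a series even if the coefficient of $\delta^j$ has only components with $q\equiv j$ mod $2$, and odd if it has only components with $q\not\equiv j$. The operator $d_\delta$ reverses parity. The map $\Theta$ preserves evenness, since it commutes with the automorphism of $TM$ which is $-1$ on vertical vectors and $1$ on horizontal ones.

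Suppose we have an even polynomial $\varphi=\phi_0+O(\delta^2)$ of the form (\ref{series}) with
\[
d_\delta\Theta(\varphi)=\delta^n\tau+O(\delta^{n+1}).
\]
For $n=2$ we can take $s=\eta=0$, by (\ref{leading}). We have $d_f\tau=0$, and $\iota_Y\phi_0\wedge\tau=0$ for all $Y$ by (G2). Write $\Pi\tau=a\wedge\mu+\lambda\wedge m$ with $a\in\Omega^1(B)$ and $m$ a section of $\cH$. Taking $Y=e_i$ and integrating over the fibres gives
\begin{equation}\label{bianchi}
a(e_i)+m\cdot[\omega_i]=0.
\end{equation}
The form $a$ is exact, because the fibre integral of $d_\delta\Theta$ is $\delta$ times the differential of the fibre integral of $\Theta$. We remove $\tau$ in two steps, in which $*$ and $J$ are those of $\phi_0$.

{\em Step 1.} If $n$ is even then $\Pi\tau=0$ by parity. If $n\ge3$ is odd, add to $\varphi$ the term
\[
\delta^{n-1}s_n\lambda+\delta^{n-2}d_\delta(u-\delta Kd_Hu)=\delta^{n-1}(s_n\lambda+\nabla u)+O(\delta^n),
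\]
where $s_n\in C^\infty(B)$ and $u$ is a normal section. Since $2n-2\ge n+1$ and $\varphi=\phi_0+O(\delta^2)$, the change in $\Theta(\varphi)$ modulo $\delta^{n+1}$ is obtained by applying $*J$. The form $*J(s_n\lambda+\nabla u)$ is fibrewise harmonic. So no error appears at order $n-1$, and $\tau$ changes by $d_H{*J}(s_n\lambda+\nabla u)$ plus a $d_f$-exact form. By Lemma \ref{algebra}, $\Pi\tau$ changes by
\[
-\tfrac23ds_n\wedge\mu+\tfrac13\lambda\wedge\textstyle\sum_ie_i(s_n)\omega_i-\nabla(*\nabla u).
\]
Thus $a$ changes by $-\frac23ds_n$ and $m^\perp$ changes by $-\cJ u$. Choose $ds_n=\frac32a$, and $\cJ u=m^\perp$ with $u=0$ on $\partial B$. The new $\Pi\tau$ then vanishes by (\ref{bianchi}). We set $h_{(n-1)/2}=u$.

{\em Step 2.} Now $\Pi\tau=0$. Regard forms along $X_b$ as translation invariant forms on the torsion-free product $T_bB\times X_b$, where $d_f$ is the exterior derivative. The $2$-form $\gamma=-G{*\tau}$ is coclosed and of type $14$. By (G3),
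\[
d_f{*J}d_f\gamma=-d_f{*d_f}\gamma=*\Delta\gamma=-\tau.
\]
Let $Z$ be the horizontal field with $\iota_Z\omega=-2(Kd_f\gamma^{0,2})^+$, and put $\eta_n=\gamma+\iota_Z\phi_0$. Then $d_f\eta_n^{0,2}=0$ and $\Pi\eta_n^{0,2}=0$. On the product, (G1) gives $d_f{*J}d_f\iota_Z\phi_0=0$. So adding $\delta^nd_\delta\eta_n$ to $\varphi$ removes $\tau$.

Both steps preserve evenness, and the proposition follows by induction.
\end{proof}
\end{prop}

By Borel's lemma we can sum $s$ and $\eta$ to smooth functions of $\delta\ge0$. We do this by multiplying each term by a cut-off function of $\delta$, which preserves $d_f\eta^{0,2}=0$ and the vanishing of $\Pi\eta^{0,2}$ on $\partial B$. From now on we write
\[
\phi=R_\delta\varphi,\qquad h^\delta=h+\delta\,\Pi\eta^{0,2}.
\]
The form $\phi$ is closed and vanishes on the fibres, and $\delta^3\phi$ has period map $\eps h^\delta$. In every $C^k$ norm of $g_\delta$,
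\begin{equation}\label{approx}
\phi=R_\delta\phi_0+O(\delta^2),\qquad d\Theta(\phi)=O(\delta^\infty),
\end{equation}
where $O(\delta^\infty)$ means $O(\delta^N)$ for every $N$.

\section{The Hessian of the volume functional}\label{sechess}
We prove that $Q$ is uniformly positive modulo diffeomorphisms. Norms, adjoints, $J$ and $Q$ now refer to $\phi$ and its metric $g$. An unlabelled norm is the $L^2$ norm, $\delta$ is small, and constants are independent of $\delta$. The symbol $|_{\partial M}$ denotes pull-back to the boundary.\\

Trivialise $M$ near $X_b$. Take coordinates on $B$ which are centred and orthonormal at $b$ and in which any nearby boundary is flat, and dilate them by $\delta^{-1}$. This identifies a neighbourhood of $X_b$ with an open subset of $D\times X_b$, where $D$ is $\R^3$ or a half-space. If $\phi_b$ is the torsion-free product structure and $\delta r$ is small, then in every $C^k$ norm
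\begin{equation}\label{chart}
\phi=\phi_b+O(\delta(1+r))\quad\text{on }\{y\in D:|y|\le r\}\times X_b,
\end{equation}
uniformly in $b$. In particular $(M,g)$ has uniformly bounded geometry up to the boundary. Its volume is $O(\delta^{-3})$.

Let $E$ be the $L^2$ closure of the forms $d\eta$ with $\eta\in\Omega^2(M)$ compactly supported in the interior. By Hodge theory with relative boundary conditions \cite{sch},
\[
E=\{d\eta:\eta\in H^1,\ \eta|_{\partial M}=0\}.
\]
Each $\chi\in E$ has a unique such primitive of least $L^2$ norm. This primitive is coclosed, and lies in $H^{k+1}$ if $\chi\in H^k$. Put
\[
E_0=\{\cL_Y\phi=d\iota_Y\phi:Y\in H^1_0(TM)\}\subset E,\qquad S=E\cap E_0^\perp.
\]

\begin{lem}\label{korn}
For $Y\in H^1_0$ we have $\|\nabla Y\|+\delta\|Y\|\le C\|\cL_Y\phi\|$. In particular $E_0$ is closed.
\begin{proof}
The Poincar\'e inequality for the fixed metric $g_B+g_f$, applied to $|Y|$, gives $\delta\|Y\|\le C\|\nabla Y\|$. Integration by parts gives
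\[
\tfrac12\|\cL_Yg\|^2=\|\nabla Y\|^2+\|{\rm div}\,Y\|^2-\int{\rm Ric}(Y,Y),
\]
and ${\rm Ric}=O(\delta^\infty)$ by (G2) and (\ref{approx}). Now use (G1).
\end{proof}
\end{lem}

Next we treat products. We will need the cases where $X$ is a K3 surface or a flat torus of dimension $6$ or $7$.

\begin{lem}\label{model}
Let $X$ be a closed manifold, and let $\phi'$ be a translation invariant torsion-free $G_2$-structure on $\R^k\times X$ inducing a product metric. Let $\Pi$ be the projection onto forms that are harmonic along $X$, and let $D$ be $\R^k$ or a half-space. If $\zeta$ is a smooth $2$-form compactly supported in the interior of $D\times X$ and $\Pi\zeta=0$, then there is $Y\in H^1_0(D\times X)$ with
\[
\|d\zeta-\cL_Y\phi'\|^2\le CQ(d\zeta),\qquad\|Y\|_{H^1}\le C\|d\zeta\|.
\]
The constant is uniform over compact families of $\phi'$.
\begin{proof}
Let $I$ be a unit cube. A Killing field $Z$ on $I\times X$ with $\Pi Z=0$ vanishes. Indeed its vertical part is Killing on each Ricci-flat slice, hence parallel along the slice, hence zero. The Killing equation then makes its horizontal part constant on slices, hence zero. By Korn's inequality and Rellich's lemma it follows that
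\begin{equation}\label{kornmodel}
\|Z\|_{H^1}\le C\|\cL_Z\phi'\|\quad\text{whenever }\Pi Z=0
\end{equation}
on $I\times X$, uniformly over compact families. Summing over cubes, (\ref{kornmodel}) also holds over $\R^k$ and over any half-space.

Extend $\zeta$ by zero to $\R^k\times X$. The projection $\Pi$ commutes with $d$, $d^*$ and the maps in (G3). On its kernel the Laplacian has a spectral gap. So we may define
\[
\alpha=\tfrac32\Delta^{-1}d^*\pi_{14}\zeta,\qquad\gamma=\pi_{14}(\zeta-d\alpha),\qquad\iota_Z\phi'=\pi_7(\zeta-d\alpha).
\]
These lie in every $H^m$ and are killed by $\Pi$. As $d^*\alpha=0$, (G3) gives $d^*\gamma=0$ and $d\gamma\in\Omega^3_{27}$. We have $d\zeta=d\gamma+\cL_Z\phi'$, so (\ref{invariance}) gives
\[
Q(d\zeta)=Q(d\gamma)=\|d\gamma\|^2.
\]
In particular $\|d\gamma\|\le\|d\zeta\|$, and (\ref{kornmodel}) gives $\|Z\|_{H^1}\le C\|d\zeta\|$. If $D=\R^k$ take $Y=Z$.

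If $D$ is a half-space, then $\cL_Z\phi'=-d\gamma$ over the opposite half-space $D'$. By (\ref{kornmodel}), $\|Z\|_{H^1(D'\times X)}\le C\|d\gamma\|$. Let $Z'$ be the field on $D\times X$ whose components are the even reflections of the components of $Z$ over $D'$. Then $Y=Z-Z'$ vanishes on the boundary, and $d\zeta-\cL_Y\phi'=d\gamma+\cL_{Z'}\phi'$ has norm at most $C\|d\gamma\|$.
\end{proof}
\end{lem}

We return to $M$ and separate the fibrewise harmonic part of an exact form from the rest.

\begin{lem}\label{split}
Let $\chi=d\eta$ with $\eta$ smooth and compactly supported in the interior. Put $u=\Pi\eta^{0,2}$. There are $\beta\in\Omega^2(B)$ and $\zeta\in\Omega^2(M)$, compactly supported in the interior, with $\Pi\zeta=0$ and $\chi=d\hat u+d\beta+d\zeta$. They satisfy
\begin{gather*}
\delta\|u\|+\|\nabla u\|+\|d\beta\|+\|\zeta\|+\|d\zeta\|\le C\|\chi\|,\\
\|d\hat u-\nabla u\|+\|\Pi d\zeta\|\le C\delta\|\chi\|.
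\end{gather*}
Consequently the least primitive of any $\chi\in E$ has norm at most $C\delta^{-1}\|\chi\|$.
\begin{proof}
Subtract $dK\eta^{0,2}$ from $\eta$, and then subtract $dK\eta^{1,1}$ from the resulting form. This arranges $K\eta=0$ without changing $\chi$ or $u$. Write $\Pi\eta=u+\beta$ and $\zeta=\eta-\hat u-\beta$. Then $\Pi\zeta=0$ and $K\zeta=0$, so
\[
\zeta=Kd_f\zeta=Kd\zeta-(Kd_H+d_HK)\zeta-KF\zeta,\qquad\Pi d\zeta=[\Pi,d_H]\zeta+\Pi F\zeta.
\]
The operators $Kd_H+d_HK$ and $[\Pi,d_H]$ are linear over $C^\infty(B)$, bounded on $L^2$ of each fibre, and independent of $\delta$. They raise the horizontal degree by one, so their norms for $g_\delta$ are $O(\delta)$. Likewise $F=O(\delta^2)$. Hence $\|\zeta\|\le C\|d\zeta\|$ and $\|\Pi d\zeta\|\le C\delta\|\zeta\|$.

The Poincar\'e inequality on $B$ gives $\delta\|u\|\le C\|\nabla u\|$. By (\ref{uhat}),
\[
\|d\hat u-\nabla u\|\le C(\delta\|\nabla u\|+\delta^2\|u\|)\le C\delta\|\nabla u\|.
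\]
The forms $\nabla u$, $d\beta$ and $(1-\Pi)d\zeta$ are mutually orthogonal for $g_\delta$. Their sum differs from $\chi$ by $O(\delta)(\|\nabla u\|+\|d\zeta\|)$, and the estimates follow.

Finally, Hodge theory on $B$ gives $\beta'$ with $d\beta'=d\beta$, $\beta'|_{\partial B}=0$ and $\delta\|\beta'\|\le C\|d\beta\|$. The primitive $\hat u+\beta'+\zeta$ has the required size, and the last claim follows by density.
\end{proof}
\end{lem}

\begin{prop}\label{coercive}
There is $c>0$ such that $Q(\chi)\ge c\|\chi\|^2$ for all $\chi\in S$ and all small $\delta$.
\begin{proof}
Since $\dist(\chi,E_0)=\|\chi\|$ on $S$, it is enough to prove
\begin{equation}\label{goal}
Q(\chi)\ge c\dist(\chi,E_0)^2-C\delta^{1/2}\|\chi\|^2
\end{equation}
on $E$. By density we may take $\chi=d\eta$ as in Lemma \ref{split}.

{\em Reduction to normal $u$.} As $h^\delta=h+O(\delta^2)$, there is a unique vector field $V$ on $B$ such that $u-\delta^{-1}dh^\delta(V)$ is normal to $h$. Its horizontal lift $\tilde V$ satisfies $\Pi(\iota_{\tilde V}\phi)^{0,2}=\delta^{-1}dh^\delta(V)$. By (\ref{chart}), $|\tilde V|\le C|u|$ and $|\nabla\tilde V|\le C(|\nabla u|+\delta|u|)$. So $\|\cL_{\tilde V}\phi\|+\delta\|\tilde V\|\le C\|\chi\|$. Replace $\eta$ by $\eta-\iota_{\tilde V}\phi$. This leaves $\dist(\chi,E_0)$ unchanged and increases $\|\chi\|$ by at most a bounded factor. By (\ref{invariance}) and (\ref{approx}) it changes $Q(\chi)$ by $O(\delta^\infty)\|\chi\|^2$. We may therefore assume that $u$ is normal.

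{\em The harmonic part.} Put $\xi=\nabla u+d\beta$. Let $Q_0$ be the quadratic form of $R_\delta\phi_0$, which differs from $Q$ by $O(\delta^2)$. In the metric $g_\delta$, Lemma \ref{algebra} gives $Q_0(\xi)=\|\nabla u\|^2+\frac23\|d\beta\|^2$. Also $Q_0(\xi,d\zeta)=Q_0(\xi,\Pi d\zeta)$. Lemma \ref{split} then gives
\begin{equation}\label{low}
\begin{aligned}
Q(\chi)&\ge\tfrac23\|\xi\|^2+Q(d\zeta)-C\delta\|\chi\|^2,\\
\dist(\chi,E_0)&\le\|\xi\|+\dist(d\zeta,E_0)+C\delta\|\chi\|.
\end{aligned}
\end{equation}

{\em The remaining part.} Cover $B$ by balls $B_j$ of $g_B$-radius $\delta^{1/2}$ with bounded overlap. Choose functions $\rho_j$ supported in $B_j$ with $\sum\rho_j^2=1$ and $|d\rho_j|_g\le C\delta^{1/2}$. Let $\phi_j,\Pi_j,Q_j$ belong to the product model (\ref{chart}) at the centre of $B_j$. Over $B_j$ we have $\phi-\phi_j=O(\delta^{1/2})$ in $C^1$, and $\Pi-\Pi_j=O(\delta^{1/2})$ as operators on $L^2$ of each fibre. Let $N_j$ be the $L^2$ norm of $|\zeta|+|d\zeta|$ over $B_j$, so that $\sum N_j^2\le C\|\chi\|^2$.

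Put $\zeta_j=(1-\Pi_j)(\rho_j\zeta)$. The projection $\Pi_j$ commutes with $d$, and $\Pi d\zeta=O(\delta)\zeta$ on each fibre. Hence
\begin{equation}\label{local}
\|d\zeta_j-\rho_jd\zeta\|\le C\delta^{1/2}N_j.
\end{equation}
Lemma \ref{model} gives $Y_j$ with $\|d\zeta_j-\cL_{Y_j}\phi_j\|^2\le CQ_j(d\zeta_j)$ and $\|Y_j\|_{H^1}\le CN_j$. The field $Y=\sum\rho_jY_j$ lies in $H^1_0(TM)$, and
\[
\Big\|d\zeta-\cL_Y\phi-\sum\rho_j(d\zeta_j-\cL_{Y_j}\phi_j)\Big\|\le C\delta^{1/2}\|\chi\|.
\]
As $Q$ is the integral of a pointwise quadratic form, (\ref{local}) also gives $\sum Q_j(d\zeta_j)=Q(d\zeta)+O(\delta^{1/2})\|\chi\|^2$. Therefore
\[
\dist(d\zeta,E_0)^2\le CQ(d\zeta)+C\delta^{1/2}\|\chi\|^2.
\]
Together with (\ref{low}) this proves (\ref{goal}).
\end{proof}
\end{prop}

\section{The linear boundary value problem}\label{secbvp}
We now pass from $L^2$ to higher Sobolev norms. The boundary problem is that of \cite{don2}, but we fix the gauge differently, so we verify ellipticity directly.\\

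For a constant $\kappa\ge0$, consider the following second order system for a $2$-form $\eta$ and a vector field $Y$:
\begin{equation}\label{system}
\begin{gathered}
d^*\big((\kappa-J)d\eta+\cL_Y\phi\big)+dd^*\eta=d^*f,\qquad\pi_7d^*d\eta=0,\\
\eta|_{\partial M}=0,\qquad(d^*\eta)|_{\partial M}=0,\qquad Y=0\text{ on }\partial M.
\end{gathered}
\end{equation}
There are $28$ unknowns, $28$ equations and $15+6+7=28$ boundary conditions. The second equation says that $d\eta$ is orthogonal to $E_0$.

\begin{lem}\label{elliptic}
The system (\ref{system}) is elliptic and satisfies the complementing condition.
\begin{proof}
Freezing the principal coefficients gives the same system for the flat structure, with $f=0$. We must exclude two kinds of solution. The first are plane waves of non-zero real frequency. The second are solutions on a half-space with non-zero real tangential frequency and exponential decay. After choosing a lattice and taking real and imaginary parts, these live on $T^7$ or on $[0,\infty)\times T^6$, and they are killed by $\Pi$.

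Pair the first equation with $dd^*\eta$, whose pull-back to the boundary is zero. This gives $dd^*\eta=0$, and pairing this with $\eta$ gives $d^*\eta=0$. Next pair the first equation with $\iota_Y\phi$. By the second equation and (\ref{invariance}) we get $\cL_Y\phi=0$, so $Y=0$ by (\ref{kornmodel}). Pairing with $\eta$ now gives $\kappa\|d\eta\|^2+Q(d\eta)=0$.

Since $\eta|_{\partial M}=0$, extension by zero commutes with $d$. Translating, mollifying and cutting off in the normal variable, we can approximate $\eta$ and $d\eta$ in $L^2$ by forms $\zeta$ and $d\zeta$ as in Lemma \ref{model}. As $d\eta$ is orthogonal to the Lie derivatives in that lemma, $\|d\eta\|^2\le CQ(d\eta)\le0$. Finally $\|\nabla\eta\|^2=\|d\eta\|^2+\|d^*\eta\|^2=0$, because the metric is flat and the boundary is totally geodesic. So $\eta=0$.
\end{proof}
\end{lem}

Let $P_E$, $P_0$ and $P_S=P_E-P_0$ be the orthogonal projections onto $E$, $E_0$ and $S$.

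\begin{prop}\label{linear}
Let $k\ge1$. For each $3$-form $f\in H^k$ there is a unique $\chi=\Gamma f\in S\cap H^k$ with $P_S(J\chi+f)=0$. Its least primitive $\eta$ satisfies
\[
\|\chi\|_{H^k}+\|\eta\|_{H^{k+1}}\le C_k\delta^{-2}\|d^*f\|_{H^{k-1}}.
\]
\begin{proof}
For fixed $\delta$ the projections are bounded on $H^k$. For $P_E$ this is the regularity theory of \cite{sch}. For $P_0$ it is regularity for the Dirichlet problem of the form $\|\cL_Y\phi\|^2$, which is coercive by Lemma \ref{korn}. The latter also shows that $P_0$ of a form in $H^k$ is $\cL_Y\phi$ with $Y\in H^{k+1}$. Thus $A_\kappa=P_S(\kappa-J)$ is a bounded operator on $S\cap H^k$.

Suppose $A_\kappa\chi=P_Sf$, with $\kappa$ in a bounded subset of $[0,\infty)$. Let $\eta$ be the least primitive of $\chi$, and define $Y$ by $\cL_Y\phi=P_0(f-(\kappa-J)\chi)$. Then $(\kappa-J)\chi+\cL_Y\phi-f$ is orthogonal to $E$, so $(\eta,Y)$ solves (\ref{system}).

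Proposition \ref{coercive} gives $\|\chi\|\le C\|P_Ef\|$, and hence $\|\cL_Y\phi\|\le C\|P_Ef\|$. Integration by parts and Lemma \ref{split} give $\|P_Ef\|\le C\delta^{-1}\|d^*f\|$. By Lemmas \ref{korn} and \ref{split},
\[
\|\eta\|+\|Y\|\le C\delta^{-2}\|d^*f\|.
\]
By Lemma \ref{elliptic} the local estimates of Agmon, Douglis and Nirenberg \cite{adn} apply on balls and half-balls of a fixed radius. Their constants are uniform by (\ref{chart}). Summing them gives
\[
\|(\eta,Y)\|_{H^{k+1}}\le C_k\big(\|d^*f\|_{H^{k-1}}+\|(\eta,Y)\|\big)\le C_k\delta^{-2}\|d^*f\|_{H^{k-1}}.
\]
This is the claimed estimate when $\kappa=0$. Taking $f=A_\kappa\chi$, it also shows that $A_\kappa$ is bounded below, locally uniformly in $\kappa$. For large $\kappa$ the operator $A_\kappa$ is invertible by a Neumann series. By the method of continuity $A_0$ is invertible.
\end{proof}
\end{prop}

\section{Construction of K3 fibred $G_2$-manifolds}\label{secconstruct}
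We solve the nonlinear equation and then adjust the fibres, keeping the assumptions of Section \ref{secformal} until Theorem \ref{main}. The gauge term is removed using the identity (G2), in the spirit of \cite[Section 10.3]{joy}.

\begin{prop}\label{nonlinear}
For small $\delta$ there is a smooth $2$-form $\eta$ with $\eta|_{\partial M}=0$ such that $\tilde\phi=\phi+d\eta$ is torsion-free. It satisfies $\eta=O(\delta^\infty)$ in every $C^k$ norm.
\begin{proof}
Write $*\Theta(\phi+\chi)=\phi+J\chi+N(\chi)$. Let $k\ge5$. By bounded geometry $H^k$ is an algebra embedded in $C^1$, with uniform constants. So for small $\chi,\chi'$,
\[
\|N(\chi)-N(\chi')\|_{H^k}\le C_k(\|\chi\|_{H^k}+\|\chi'\|_{H^k})\|\chi-\chi'\|_{H^k}.
\]
By (\ref{approx}), $\|d^*\phi\|_{H^{k-1}}=O(\delta^\infty)$. Proposition \ref{linear} shows that, for $\delta$ small depending on $k$, the map $\chi\mapsto\Gamma(\phi+N(\chi))$ is a contraction of the ball of radius $\delta^3$ in $S\cap H^k$. Its fixed point $\chi=d\eta$ satisfies $\|\eta\|_{H^{k+1}}=O(\delta^\infty)$. By uniqueness it coincides with the fixed point for $k=5$, which is the one we use.

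The fixed point equation says that $P_S{*\Theta}(\tilde\phi)=0$. Hence $P_E{*\Theta}(\tilde\phi)=\cL_Y\phi$ for some $Y\in H^1_0$. The form $\cL_Y\tilde\phi=d\iota_Y\tilde\phi$ lies in $E$. Applying (G2) to the closed form $\tilde\phi$,
\[
\langle\cL_Y\phi,\cL_Y\tilde\phi\rangle=\int_Md\iota_Y\tilde\phi\wedge\Theta(\tilde\phi)=-\int_M\iota_Y\tilde\phi\wedge d\Theta(\tilde\phi)=0.
\]
Using Lemma \ref{korn} we obtain
\[
\|\cL_Y\phi\|^2=-\langle\cL_Y\phi,\cL_Y\chi\rangle\le C\|\cL_Y\phi\|\,\|\chi\|_{C^1}\|Y\|_{H^1}\le C\delta^2\|\cL_Y\phi\|^2.
\]
So $Y=0$, and therefore $d\Theta(\tilde\phi)=0$.

Finally, $(\eta,0)$ is a $C^{2,1/2}$ solution of (\ref{system}) with $\kappa=0$ and $f=\phi+N(d\eta)$. The linearisation of this nonlinear system has principal part close to that in Lemma \ref{elliptic}, so it is again an elliptic boundary value problem. Hence $\eta$ is smooth up to the boundary \cite[Chapter 6]{mor}.
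\end{proof}
\end{prop}

The next step is McLean's deformation argument \cite{mcl}, applied to all fibres at once.

\begin{prop}\label{fibres}
For small $\delta$ there is a diffeomorphism $\Psi$ of $M$, equal to the identity on $\partial M$, such that $\Psi^*\tilde\phi$ vanishes on every fibre. Moreover $\Psi^*\tilde\phi=\phi+d\eta'$, where $\eta'|_{\partial M}=0$ and $\eta'=O(\delta^\infty)$ in every $C^k$ norm.
\begin{proof}
Admissibility is an open condition, so $h$ extends as an admissible section over a slightly larger base. This gives an extension $M^+$ of $M$, together with $\phi_0$ and $\lambda_1$. Extending $s$ and the $2$-forms in (\ref{series}) and Proposition \ref{nonlinear}, we extend $\tilde\phi$ to a closed form on $M^+$ which is $R_\delta\phi_0+O(\delta^2)$ in every $C^k$ norm.

For $b\in B$ let $\nu$ be a horizontal vector field along $X_b$ with mean zero, and put $\mathcal F_b(\nu)=(\exp\nu)^*\tilde\phi$, using the exponential map of $g_\delta$. This is a closed, hence exact, $3$-form on $X_b$. So $\mathcal F_b$ is a smooth map from small $C^{k+1,\alpha}$ fields of mean zero to exact $C^{k,\alpha}$ forms. Its derivatives in $\nu$ and $b$ are uniformly bounded.

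The derivative of $\mathcal F_b$ at $0$ is $\nu\mapsto d(\iota_\nu\tilde\phi|_{X_b})$. Up to $O(\delta^2)$ this is $d$ acting on self-dual forms orthogonal to the harmonic ones. By Hodge theory it is an isomorphism onto the exact forms, with uniformly bounded inverse. Also $\mathcal F_b(0)=d\eta|_{X_b}$ is $O(\delta^\infty)$ with all its derivatives, and it is zero for $b\in\partial B$.

The implicit function theorem gives a unique small zero $\nu_b$, depending smoothly on $b$. The resulting field $\nu$ on $M$ is smooth by elliptic regularity, is $O(\delta^\infty)$ in every $C^k$ norm, and vanishes on $\partial M$. So $\Psi=\exp\nu$ is $C^1$-close to the inclusion $M\to M^+$ and fixes $\partial M$. It is therefore a diffeomorphism of $M$. The last claim follows from the homotopy formula for $\exp(t\nu)$, $0\le t\le1$.
\end{proof}
\end{prop}

\begin{thm}\label{main}
Let $B$ be a compact connected oriented $3$-manifold, possibly with boundary. Let $h$ be an admissible section and $\pi:M\to B$ the associated K3 bundle. Measure tensors on $M$ with the metric $g_B+\eps g_f$. Then $h$ is maximal if and only if there are torsion-free $G_2$-structures $\Phi_\eps$ on $M$, for a sequence $\eps\to0$, with
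\[
\sup_M|\Phi_\eps-(\lambda+\eps\omega)|\to0.
\]
If $h$ is maximal, then $\Phi_\eps$ exists for all small $\eps>0$ and can be chosen smooth up to the boundary with the following properties.
\begin{enumerate}
\item[(i)] Every fibre of $\pi$ is coassociative.
\item[(ii)] $\eps^{k/2}|\nabla^k(\Phi_\eps-\lambda-\eps\omega)|\le C_k\eps$ for every $k\ge0$.
\item[(iii)] The period map is $\eps h_\eps$, where $h_\eps=h$ on $\partial B$ and $h_\eps$ has an asymptotic expansion $h+\eps h_1+\eps^2h_2+\cdots$ in $C^\infty(B)$.
\item[(iv)] If some ball in $B$ carries no non-zero parallel vector field for $g_B$, then $\Phi_\eps$ has holonomy equal to $G_2$ for small $\eps$.
\end{enumerate}
\begin{proof}
Suppose first that such a sequence exists. Then $\varphi_\eps=\delta^{-3}R_\delta^{-1}\Phi_\eps$ tends uniformly to $\phi_0$, and $d_\delta\Theta(\varphi_\eps)=0$. Let $u$ be a section of $\cH$ supported in the interior. By (\ref{uhat}),
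\[
0=\delta^{-1}\int_M\Theta(\varphi_\eps)\wedge d_\delta(u-\delta Kd_Hu)\longrightarrow\int_M\Theta_0\wedge\nabla u=\int_B\sum_idh(e_i)\cdot\nabla_{e_i}u\;\lambda.
\]
Hence $h$ is maximal.

Conversely let $h$ be maximal. If $B$ is closed, then $\theta_{ij}=0$ by Ishihara's theorem \cite{ish} that complete maximal positive submanifolds of $\R^{p,q}$ of dimension $p$ are totally geodesic. Lemma \ref{curvature} gives $F=0$, and by (\ref{leading}) we can take $\Phi_\eps=\lambda+\eps\omega$. In this case $g_B$ is flat and (iv) is vacuous.

If $\partial B\ne\emptyset$, put $\Phi_\eps=\delta^3\Psi^*\tilde\phi$. Then (i) and (ii) follow from Proposition \ref{fibres} and (\ref{approx}). The form $\eta'$ is closed on each fibre, and we can take $h_\eps=h^\delta+\delta[\eta'|_{X_b}]$. So (iii) follows from Proposition \ref{formal}.

For (iv), let $B'$ be the ball, and suppose that for a sequence $\eps\to0$ the simply connected manifold $\pi^{-1}(B')$ has holonomy smaller than $G_2$. By Berger's classification the holonomy representation is reducible. The local de Rham splitting has a Ricci-flat factor of dimension at most $3$, which is flat. So $\Psi^*\tilde\phi$ has a parallel unit vector field $Y$ on $\pi^{-1}(B')$. By (ii), $\nabla Y=O(\delta^2)$ for $g_\delta$.

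Let $y_i$ be the components of $Y$ along the lifts of the $g_\delta$-orthonormal fields $\delta e_i$. By (\ref{chart}), the $y_i$ and the vertical part of $Y$ have derivatives $O(\delta)$. A K3 surface has no parallel vector field, so the vertical part is $O(\delta)$. Hence the fibre average $V=\sum\bar y_ie_i$ has $g_B$-length $1+O(\delta)$. Now $g_\delta$ is a Riemannian submersion metric, and averaging commutes with horizontal differentiation because $L_i\mu=0$. Averaging the horizontal part of $\nabla Y=O(\delta^2)$ therefore gives $\nabla V=O(\delta)$ for $g_B$. A subsequence of the $V$ converges to a parallel unit field on $B'$, a contradiction.
\end{proof}
\end{thm}

\section{Correction to the maximal submanifold equation}\label{secdefect}
For flat torus fibres the period map is exactly maximal. We show that for K3 fibres this can fail at first order. Let $\Pi^-$ be the fibrewise projection onto harmonic anti-self-dual forms, and recall the functions $c_{ij}$ from (\ref{cofactor}).

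\begin{thm}\label{defect}
For the structures constructed in Theorem \ref{main}, the mean curvature of $h_\eps$ is
\begin{equation}\label{cubic}
\eps\,\Pi^-\Big(\sum_{i,j}G(c_{ij})\,\theta_{ij}\Big)+O(\eps^2).
\end{equation}
There are admissible maximal sections over a ball for which the coefficient of $\eps$ is non-zero. For these $h_1\ne0$, and for small $\eps$ the structure $\Phi_\eps$ has holonomy $G_2$ and its period map is not maximal.
\begin{proof}
For closed $B$ there is nothing to prove. Otherwise the mean curvature is $-\eps\cJ h_1+O(\eps^2)$, and $\cJ h_1=m^\perp$ for the section $m$ arising at the stage $n=3$ of Proposition \ref{formal}.

At that stage $\varphi=\phi_0+\delta^2\varphi_2+O(\delta^3)$ with $\varphi_2=\lambda_1+d_f\eta_2$, so $\Pi\varphi_2=0$. The coefficient of $\delta^2$ in $\Theta(\varphi)$ is $\Theta_2=*J\varphi_2$. It satisfies
\[
\Pi\Theta_2=0,\qquad d_f\Theta_2=-F\mu,\qquad\Pi\tau=\Pi d_H\Theta_2.
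\]
Write $\Theta_2^{2,2}=\sum*_Be^i\wedge\sigma_i'$. By Lemma \ref{curvature}, $\sigma_i'-\sigma_i$ is closed on each fibre. It is orthogonal to harmonic forms, so it is exact.

Let $v$ be a normal section. Then $\int_{X_b}\sigma_i'\wedge v=0$ for all $b$, and $L_iv$ is closed. Differentiating $\omega_j\wedge v=0$ gives $\omega_j\wedge L_iv=\langle\theta_{ij},v\rangle\mu$. Hence
\[
m\cdot v=\sum_i\int_{X_b}L_i\sigma_i'\wedge v=-\sum_i\int_{X_b}\sigma_i\wedge L_iv=\sum_{i,j}\int_{X_b}G(c_{ij})\langle\theta_{ij},v\rangle\mu.
\]
On anti-self-dual forms the cup product is minus the $L^2$ product, so this proves (\ref{cubic}).

For an example, fix a hyperk\"ahler K3 surface $X$ with self-dual cohomology $P$. It has a harmonic anti-self-dual form $\theta$ of non-constant length. Otherwise, by polarisation, a basis of the $19$-dimensional space of such forms would be pointwise independent in a bundle of rank $3$.

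Let $A$ be a symmetric trace-free matrix with $\det A\ne0$. By the Cauchy--Kovalevskaya theorem there is a germ of a maximal hypersurface in $P\oplus\R[\theta]\cong\R^{3,1}$ with tangent space $P$ and $\theta_{ij}=A_{ij}\theta$ at the origin. It is admissible over a small closed ball. At the origin $(c_{ij})$ is $|\theta|^2$ times the cofactor matrix of $A$. So the $L^2$ product of $\theta$ with the coefficient of $\eps$ in (\ref{cubic}) is
\[
3\det A\int_X|\theta|^2\,G(|\theta|^2)\,\mu\ne0.
\]
By the Gauss equation the Ricci tensor of $g_B$ at the origin is a positive multiple of $A^2$. Hence $g_B$ has no parallel vector field, and Theorem \ref{main}(iv) applies.
\end{proof}
\end{thm}

\begin{rem}
On a flat torus harmonic forms are parallel, so $G(c_{ij})=0$ and the cubic term vanishes, in agreement with Baraglia's theorem. It also vanishes when $h$ is the product of a line and a surface, which is the case corresponding to a Calabi--Yau $3$-fold times a line.
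\end{rem}

\end{document}
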